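# The Aldous–Diaconis conjecture for the East process is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous and Diaconis conjectured in 2002 that the East process at vanishing density has a scaling limit in which particles emit waves that instantaneously resample an interval. We disprove this for every choice of time scale. The probability of a macroscopic excursion within a small rescaled time $t$ is not of order $t$. It is $\exp(-2^{(1+o(1))\sqrt{2\log_2(1/t)}})$. We also prove that nontrivial subsequential scaling limits exist and are reversible Markov processes. The passage from the half-line to the line adapts the barrier method of Bressaud and Fournier for one-dimensional forest fires.

## 1. Introduction

### The model

Each site $i$ is occupied ($\eta_i=1$) or empty ($\eta_i=0$). It has a rate-one Poisson clock whose rings carry independent Bernoulli($p$) coins. A ring at $i$ is *legal* if $\eta_{i-1}=1$, and then $\eta_i$ is replaced by the coin. We work on $\mathbb Z$, or on the half-line $\{1,2,\dots\}$ with $\eta_0\equiv1$. The product Bernoulli($p$) measure $\pi$ is reversible.

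Write $\varnothing$ for the empty configuration and $\rho_i$ for the time of the first legal ring at $i$. The half-line process restricted to $[1,L]$ is an irreducible Markov chain, with generator $\mathcal L_L$ and Dirichlet form
$$\mathcal D_L(f)=\sum_{i=1}^L\pi(\eta_{i-1}\operatorname{Var}_i f).$$
Let $T(L)$ be its inverse spectral gap. Then $\tau=\sup_LT(L)$ is the relaxation time of both infinite systems [1, 3]. Throughout, $p\le1/32$, and $c,C$ are positive absolute constants.

### The conjecture

For the half-line process, put
$$F_p(x,s)=\mathbb P_\varnothing(\text{some site }i>x/p\text{ is occupied during }[0,s]).$$
Aldous and Diaconis [1, Conjecture 3] conjectured that there are a time scale $\theta(p)$ and a function $G$ such that, for each $x>0$ and all $\omega(p)\downarrow0$ sufficiently slowly,
$$F_p(x,\omega(p)\theta(p))\sim G(x)\,\omega(p)\qquad(p\to0).\tag{AD}$$
They expected $\theta\asymp\tau$. For the stationary process, they accordingly predicted that
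$$\Xi^p_t=\{pi:\eta_i(t\theta(p))=1\}$$
converges to a *wave process*, described as follows.

- At a fixed time it is a Poisson process of intensity one.
- Each particle emits waves of length greater than $l$ at rate $G(l)$.
- A wave of length $l$ from $y$ replaces the configuration in $(y,y+l]$ by a fresh Poisson sample.

As is implicit in this description, $G$ is finite and not identically zero, and particles have positive lifetimes. On the half-line the permanent particle at $0$ emits waves, but we omit it from $\Xi^p_t$.

### Previous results

Aldous and Diaconis [1] determined $\log\tau$ up to a factor 2. Cancrini, Martinelli, Roberto and Toninelli [3] found its exact asymptotics. The best results at the relevant length scales are due to Chleboun, Faggionato and Martinelli [4] (see also [6]):

- $T(L)=n!\,p^{-n}2^{-\binom n2}p^{O(1)}$ for $L=O(1/p)$, where $n=\lceil\log_2L\rceil$.
- $T(d/p)\asymp T(d'/p)$ for fixed $d,d'>0$.
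- For $L\asymp p^{-\gamma}$ with $\gamma<1$, the ratio $T(\lambda L)/T(L)$ exceeds a positive power of $1/p$ if $\lambda=\lambda(\gamma)$ is large enough. One can take $\lambda=2$ if $\gamma<1/2$.

They single out the conjecture as a challenging open problem [4], and note that their findings are consistent with it [5]. To my knowledge it has remained open, and no scaling limit at length $1/p$ has been constructed, even along a subsequence.

### New results

**Theorem 1.** *Let $\theta(p)>0$ be arbitrary.*

*(a) There is no $x>0$ for which (AD) holds with $0<G(x)<\infty$.*

*(b) On the line or half-line, suppose that the finite-dimensional distributions of $\Xi^p$ converge to those of $\Xi$ along some sequence $p\to0$. Then either $\Xi_0$ and $\Xi_t$ are independent for every $t>0$, or, for all $a>0$ and $m\ge1$,*
$$\mathbb P\big(\Xi_0\cap(0,2a)=\varnothing,\ \Xi_t\cap(a,2a)\ne\varnothing\big)=O(t^m)\qquad(t\to0).\tag{1}$$
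*In neither case is $\Xi$ a wave process.*

To find the law that replaces (AD), we need ratios of relaxation times without the $p^{O(1)}$ error.

**Theorem 2.** *(a) If $pL\le1$ and $0\le w<L$ is an integer, then*
$$T(2L)\ge\frac{c}{pL}\,T(L),\qquad T(2L-w)\le\frac{6}{p(w+1)}\,T(L).$$
*(b) If $k=\log_2\frac1{pL}\ge3$, then*
$$\frac{k^2}2-Ck\le\log_2\frac{\tau}{T(L)}\le\frac{k^2}2+Ck\log k.$$

The upper bounds use the bisection method of [3]. The lower bounds are the new part. In particular, they give time scale separation with $\lambda=2$ for every $\gamma<1$.

**Theorem 3.** *For $0<t<1$, let $\ell=p\min\{L:T(L)\ge t\tau\}$. For every $x>0$, all $t<t_0(x)$ and all $p<p_0(x,t)$,*
$$\ell^{Cx/\ell}\le F_p(x,t\tau)\le\ell^{cx/\ell},\qquad\Big|\log_2\frac1\ell-\sqrt{2\log_2(1/t)}\Big|\le C\log\log\frac1t.$$

**Theorem 4.** *Take $\theta=\tau$, on the line or half-line. Every sequence $p\to0$ has a subsequence along which the finite-dimensional distributions of $\Xi^p$ converge. Every limit $\Xi$ is a stationary reversible Markov process with Poisson marginals. Its $L^2$ semigroup is strongly continuous and has spectral gap at least $1$. It satisfies (1), and for every bounded open interval $I$,*
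$$\mathbb P(\Xi_t\cap I=\Xi_0\cap I)\to1\qquad(t\to0).\tag{2}$$

Point configurations carry the vague topology. I do not claim that the limit is independent of the subsequence.

### Method

Bressaud and Fournier [2, Section 3] control the forest fire process by *barriers*. A block of the natural length stops all influence during a time interval of the natural duration. It does so with probability bounded below uniformly in the small parameter, whatever happens outside the block. Estimates for disjoint blocks then multiply, and the scaling limit can be built in finite boxes.

We follow this scheme in Section 6.4, and our other block estimates resemble it. Their barriers are explicit patterns of Poisson marks. Ours are empty blocks, controlled by an eigenfunction and the forward–backward martingale decomposition of Lyons and Zheng [8]. A macroscopic barrier fails by time $t\tau$ with probability $O(t)$, whatever happens on its left. Two barriers therefore both fail with probability $O(t^2)$, whereas a single wave would cross both with probability of order $t$.

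## 2. Barriers

We often use the bound $(1-p)^L\ge1/4$ for $pL\le1$. We also use two standard facts [1, 4].

**Orientation.** The trajectory of the sites $\le a$ depends only on their initial states, clocks and coins. Given these, the sites $>a$ evolve as an East process with the prescribed *boundary trajectory* $b(s)=\eta_a(s)$. Boundary trajectories are $\{0,1\}$-valued, with finitely many jumps in bounded intervals.

**Coalescence.** Run the half-line process from all initial states with the same clocks and coins. The first legal ring at $L$ of the process started from $\varnothing$ is legal for all of them, and from then on they agree on $[1,L]$. This follows by induction on $L$, since that ring is preceded by a legal ring at $L-1$.

The next lemma concerns the chain killed at a legal ring. For related uses of this chain see [6, Appendix] and [7].

**Lemma 5.** *The function $T$ is nondecreasing. For each $L$ there is $\varphi:\{0,1\}^{L-1}\to(0,1]$ with $\varphi(\varnothing)=1$ and*
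$$\mathcal D_{L-1}(\varphi)+\pi(\eta_{L-1}\varphi^2)\le1/T(L).\tag{3}$$
*Moreover,*
$$\mathbb P_\varnothing(\rho_L>s)\le(1-p)^{-L/2}e^{-s/T(L)}.\tag{4}$$
*From any initial state, the total variation distance of $\eta_{[1,L]}(s)$ from $\pi$ is at most the right side of (4).*

*Proof.* The operator $\mathcal H_L=-\mathcal L_{L-1}+\eta_{L-1}$ is self-adjoint in $L^2(\pi)$, and $\mathbb P_\eta(\rho_L>s)=e^{-s\mathcal H_L}1(\eta)$. By Perron–Frobenius, its least eigenvalue $\mu_L$ has a positive eigenfunction $\varphi$, proportional to $\lim_{s\to\infty}e^{\mu_Ls}\mathbb P_\eta(\rho_L>s)$. By coalescence, $\varphi$ is maximal at $\varnothing$. Normalize it by $\varphi(\varnothing)=1$.

Under $\mathbb P_\varnothing$ the times $\rho_L$ increase with $L$, so $\mu_L$ is nonincreasing. If $i\le L$ and $g$ depends only on $[1,i-1]$, then
$$-\mathcal L_L\big[g\,(\eta_i-p)\big]=(\mathcal H_ig)(\eta_i-p).$$
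These functions and the constants span all functions on $\{0,1\}^L$. Hence $1/T(L)=\min_{i\le L}\mu_i=\mu_L$.

The left side of (3) equals $\mu_L\pi(\varphi^2)\le\mu_L$. Inequality (4) follows from $\|e^{-s\mathcal H_L}1\|_2\le e^{-\mu_Ls}$ and $\pi(\varnothing)\ge(1-p)^L$. The last assertion follows from coalescence. ∎

**Lemma 6 (barrier estimate).** *Let $pL\le1$ and $K=200$. Run the process on $[1,L]$ with any deterministic boundary trajectory $b$.*

*(a) If $[1,L-1]$ is initially empty, then $\mathbb P(\rho_L\le s)\le Ks/T(L)$.*

*(b) If $[1,L]$ is initially empty, it is nonempty at time $s$ with probability at most $4pL$.*

*Proof.* Both values of the boundary give generators that are self-adjoint in $L^2(\pi)$. So $\pi$ is preserved, and the probability in (b) is at most $(1-\pi(\varnothing))/\pi(\varnothing)\le4pL$.

Part (a) is trivial for $L=1$, since $T(1)=1$. For $L\ge2$, start the chain on $[1,L-1]$ from $\pi$. Its generator $\mathcal L^u$ at time $u$ has Dirichlet form at most $\mathcal D_{L-1}$. With $\varphi$ from Lemma 5, the martingale
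$$N_r=\varphi(\eta(r))-\varphi(\eta(0))-\int_0^r\mathcal L^u\varphi(\eta(u))\,du$$
therefore satisfies $\mathbb EN_s^2\le2s\mathcal D_{L-1}(\varphi)$.

By self-adjointness, the chain reversed from time $s$ is the chain with boundary $b(s-\cdot)$, started from $\pi$. Its corresponding martingale $\widehat N$ satisfies the same bound. At every time $r\le s$ that is not a jump time,
$$2\big(\varphi(\eta(r))-\varphi(\eta(0))\big)=N_r-\widehat N_s+\widehat N_{s-r}.$$
By Doob's inequality, the supremum of the absolute value of the right side has $L^2$ norm at most $5\sqrt{2s\mathcal D_{L-1}(\varphi)}$. Thus
$$\mathbb P\Big(\sup_{r\le s}|\varphi(\eta(r))-\varphi(\eta(0))|\ge\tfrac12\Big)\le50s\,\mathcal D_{L-1}(\varphi).$$

Suppose $\eta(0)=\varnothing$ and $\rho_L\le s$. Then either the displayed event occurs, or the clock at $L$ rings at a time when $\eta_{L-1}=1$ and $\varphi>1/2$. The expected number of such rings is at most $4s\,\pi(\eta_{L-1}\varphi^2)$. By (3),
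$$\mathbb P(\eta(0)=\varnothing,\ \rho_L\le s)\le50s/T(L).$$
Divide by $\pi(\varnothing)\ge1/4$. ∎

**Corollary 7.** *(a) Let $pL\le1$. On the line or half-line, from any configuration that is empty on $(a,a+mL]$,*
$$\mathbb P(\rho_{a+mL}\le s)\le(Ks/T(L))^m.$$
*(b) Let $pL\le1/32$. Run two processes on $[1,L]$ with the same clocks and coins and any two boundary trajectories. Suppose both are initially empty on $[1,L-1]$. With probability at least $2^{-\lceil8Ks/T(L)\rceil}$, neither has a legal ring at $L$ by time $s$.*

*Proof.* (a) The event implies $\rho_{a+iL}\le s$ for all $1\le i\le m$. Condition on all clocks and coins at sites $\le a+(i-1)L$. This determines the first $i-1$ of these events. By Lemma 6(a), the $i$-th has conditional probability at most $Ks/T(L)$.

(b) Consider a period of length $T(L)/(8K)$. In each process, a legal ring at $L$ during the period has probability at most $1/8$. So does the event that $[1,L-1]$ is nonempty at its end. With probability at least $1/2$ none of these four events occurs, and we can iterate. ∎

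## 3. Proof of Theorem 2

**The lower bound in (a).** Start from $\varnothing$ and put $S=\rho_L$. Lemma 6(a) and (4) give
$$T(L)/(2K)\le\mathbb ES\le2T(L),\qquad\mathbb E\rho_{2L}\le4T(2L).$$
Let $S+R$ be the first time at or after $S$ at which $[1,L]$ is empty. This is a regeneration time for the chain on $[1,L]$, and that chain is nonempty during $[S,S+R)$. The renewal–reward theorem gives
$$\frac{\mathbb ER}{\mathbb ES+\mathbb ER}\le1-(1-p)^L.$$
Hence $\mathbb ER\le4pL\,\mathbb ES\le8pL\,T(L)$.

The block $(L,2L]$ is empty at time $S$. Call the cycle *bad* if there is a legal ring at $2L$ during $[S,S+R]$, or if $(L,2L]$ is nonempty at time $S+R$. Condition on the clocks and coins of $[1,L]$ and apply Lemma 6 to $(L,2L]$. This gives
$$\mathbb P(\text{bad})\le K\,\mathbb ER/T(L)+4pL\le(8K+4)pL.$$

We always have $\rho_{2L}\ge S$. If the cycle is not bad, the chain on $[1,2L]$ restarts from $\varnothing$ at time $S+R<\rho_{2L}$. Therefore
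$$\mathbb E\rho_{2L}\ge\mathbb ES+(1-\mathbb P(\text{bad}))\,\mathbb E\rho_{2L}.$$
So $4T(2L)\ge\mathbb ES/\mathbb P(\text{bad})\ge cT(L)/(pL)$.

**The upper bound in (a).** We use the two-block inequality of [3]. If $X_1,X_2$ are independent and $E$ is an event determined by $X_1$, then
$$\big(1-\sqrt{1-\mathbb P(E)}\big)\operatorname{Var}f\le\mathbb E[\operatorname{Var}_1f+\mathbf 1_E\operatorname{Var}_2f].$$
Indeed, write $\mathbb E_j$ for the average over $X_j$. The operator of the right side acts as $\mathrm{Id}-\mathbb E_1$ on functions of $X_1$. On their orthogonal complement it acts as $\mathrm{Id}-\mathbb E_1+\mathbf 1_E$, whose least eigenvalue is $1-\sqrt{1-\mathbb P(E)}$.

Let $0\le w<a<M$ and $L\ge\max(a,M-a+w)$. Take the blocks $[1,a]$ and $(a,M]$, and let $E$ be the event that $[a-w,a]$ contains a particle. For the first term, use the Poincaré inequality on $[1,a]$. For the second, condition on the leftmost particle $y$ of $[a-w,a]$ and on the sites to its left. The variance over $(a,M]$ is on average at most the variance over $(y,M]$, to which the Poincaré inequality applies. We obtain
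$$\operatorname{Var}f\le\frac{T(L)}{1-e^{-p(w+1)/2}}\Big(\mathcal D_M(f)+\sum_{a-w<i\le a}\pi(\eta_{i-1}\operatorname{Var}_if)\Big).\tag{5}$$
Take $a=L$ and $M=2L-w$. Since $1-e^{-u/2}\ge u/3$ on $[0,1]$, this proves (a).

**Part (b).** We first show that $\tau\le CT(\lceil1/p\rceil)$. For $pL\ge1$, set
$$M=\lfloor3L/2\rfloor,\qquad n=\lceil\sqrt{pL}\rceil,\qquad w=\lfloor L/(2n)\rfloor.$$
Average (5) over $a=L-jw$, $0\le j<n$. The intervals $(a-w,a]$ are disjoint, so
$$T(\lfloor3L/2\rfloor)\le\frac{1+(pL)^{-1/2}}{1-e^{-\sqrt{pL}/8}}\,T(L).$$
Iterate from $L=\lceil1/p\rceil$. After $j$ steps $pL\ge(5/4)^j$, so the product of the factors is bounded by an absolute constant, as claimed.

Now let $pL=2^{-k}$ with $k\ge3$. Define $L_0=L$ and $L_{i+1}=2L_i-\lfloor L_i/k\rfloor$. For $i\le2k$ we have $L_i\ge(2-1/k)^iL\ge2^{i-2}L$. So the first $m$ with $pL_m\ge1$ is at most $\lceil k\rceil+2$. For $i<m$, part (a) gives
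$$T(L_{i+1})\le24k\,2^{k-i}\,T(L_i).$$
Multiplying and using $\tau\le CT(L_m)$ gives the upper bound. For the lower bound, multiply the inequalities $T(2^{i+1}L)\ge c\,2^{k-i}T(2^iL)$ over $0\le i\le\lfloor k\rfloor$. ∎

By (b) and monotonicity, for every $\delta>0$ there is $C_\delta$ such that
$$\tau\le C_\delta T(L)\quad\text{whenever }pL\ge\delta.\tag{6}$$

## 4. Proof of Theorem 1

**(a)** "Sufficiently slowly" means that (AD) holds for all $\omega\downarrow0$ above some fixed function $\omega_0(p)\to0$.

Suppose first that $\theta/\tau$ is bounded along some sequence $p\to0$. Apply Corollary 7(a) with $m=2$ and $L=\lfloor\min(x,1)/(2p)\rfloor$. By (6), along that sequence,
$$F_p(x,\omega\theta)\le(K\omega\theta/T(L))^2=O(\omega^2).$$
This contradicts $G(x)>0$.

Otherwise $\theta/\tau\to\infty$. Choose $\omega\ge\omega_0$ decreasing to $0$ so slowly that $\omega\theta/\tau\to\infty$. By (4) with $L=\lfloor x/p\rfloor+2$, we have $F_p(x,\omega\theta)\to1$. This contradicts $G(x)<\infty$.

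**(b)** If $\theta/\tau\to\infty$ along a subsequence, then $\Xi_0$ and $\Xi_t$ are independent, because correlations between $\Xi^p_0$ and $\Xi^p_t$ are at most $e^{-t\theta/\tau}$.

Otherwise $\theta/\tau$ is bounded. Apply Corollary 7(a) with $L=\lfloor\min(a,1)/(mp)\rfloor$. By (6), the event in (1) for $\Xi^p$ has probability $O(t^m)$, uniformly in small $p$. The marginals of $\Xi$ are Poisson and almost surely have no point at $0$, $a$ or $2a$. So the bound passes to the limit.

It remains to check that a wave process satisfies neither alternative. For small $t$, its states at times $0$ and $t$ share a particle with positive probability. Independent Poisson processes do not.

Next choose $a$ with $G(3a)>0$. With positive probability, $(0,2a)$ is initially empty and there is a particle in $(-a,0]$. (On the half-line, take the permanent particle.) This particle has positive lifetime, so it emits a wave longer than $3a$ before time $t$ with probability $(G(3a)+o(1))t$. Such a wave makes the configuration in $(0,2a)$ Poisson and independent of the past.

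That configuration stays Poisson afterwards; this is the conditional stationarity of [1, Section 3.1]. Waves from the left resample initial segments independently of their contents, and waves from inside preserve the Poisson law. Hence $(a,2a)$ is nonempty at time $t$ with conditional probability $1-e^{-a}$. The probability in (1) is therefore at least a positive multiple of $t$, and (1) fails for $m=2$. ∎

## 5. Proof of Theorem 3

Write $L=\ell/p$, $k=\log_2(1/\ell)$ and $u=\log_2(1/t)$.

**The size of $\ell$.** Since $T(L)\ge t\tau$, Theorem 2(b) gives $k\le\sqrt{2u}+C$. In particular, $L\to\infty$ as $p\to0$ with $t$ fixed. Since $T(L-1)<t\tau$, (6) shows that $p(L-1)\le1/8$ when $t$ is small. Theorem 2(b) applied to $L-1$ then gives $k\ge\sqrt{2u}-C\log u$.

**Upper bound.** By Theorem 2(a), $Kt\tau/T(2L)\le C\ell\le\ell^{1/2}$. Apply Corollary 7(a) to $\lfloor x/(2\ell)\rfloor\ge x/(4\ell)$ blocks of length $2L$. This gives $F_p(x,t\tau)\le\ell^{x/(8\ell)}$.

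**Lower bound.** We create a chain of particles with slowly decreasing gaps. Each gap is a barrier that protects a particle while it creates the next one. Put
$$M=\Big\lfloor\frac{L-1}4\Big\rfloor,\quad\mu=pM,\quad m=\Big\lceil\frac{2x}\mu\Big\rceil,\quad w=\Big\lfloor\frac M{2m}\Big\rfloor,\quad M_i=M-iw.$$
For small $t$ and then small $p$, we have $\ell/5\le\mu\le\ell/4$, $m\le3x/\mu$ and $pw\ge\mu^2/(12x)$. Also $M_i\ge M/2$ for $0\le i\le m$. Two applications of Theorem 2(a) give $T(M)\le C\mu^2t\tau$.

We make steps $i=0,\dots,m-1$, of durations $d_i=T(M_i)\log(2/\mu^3)$. At the start of step $i$ there is a particle at $y_i$, with $y_0=0$. For $i\ge1$, the $M_i$ sites immediately to its left are empty. The step *succeeds* if:

1. the site $y_i$ stays occupied throughout the step;
2. at the end of the step, the next particle to its right is at a site $y_{i+1}\in(y_i+M_{i+1},\,y_i+M_i]$.

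Success sets up the hypothesis for the next step.

Given the past, the first event depends only on clocks and coins at sites $\le y_i$. By Corollary 7(b), its probability is at least $2^{-\lceil8K\log(2/\mu^3)\rceil}\ge\mu^C$.

Given also the first event, the block $(y_i,y_i+M_i]$ evolves with an occupied boundary. The second event has $\pi$-probability at least $pw/4\ge2\mu^3$. By Lemma 5, the block ends the step within distance $2e^{-d_i/T(M_i)}=\mu^3$ of $\pi$. So the second event has conditional probability at least $\mu^3$.

Thus all steps succeed with probability at least $\mu^{Cm}\ge\ell^{C'x/\ell}$. In that case $y_m>mM/2\ge x/p$. The total time is at most
$$mT(M)\log(2/\mu^3)\le Cx\mu\log(1/\mu)\,t\tau\le t\tau$$
when $t$ is small. ∎

## 6. Proof of Theorem 4

The main issue is the Markov property: the limit must not remember microscopic information about particle positions. We treat the half-line first.

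Let $\mathcal G$ be the class of functions $g(\chi)=\exp(-\sum_{y\in\chi}\psi(y))$, where $\psi\ge0$ is Lipschitz with compact support in $(0,\infty)$. These functions determine convergence in law of point processes. Their span is dense in $L^2(\Pi)$, where $\Pi$ is the Poisson law. Write $g_p(\eta)=g(\{pi:\eta_i=1\})$, and let $P_s$ be the East semigroup.

### 6.1. Continuity in time

Let $I$ be a bounded interval, $0<\delta<1$ and $d=\lfloor\delta/p\rfloor$. In equilibrium, a given particle has another particle among the $d-1$ sites on its left with probability at most $\delta$. If it has none, it disappears by time $t\tau$ with probability at most $Kt\tau/T(d)$, by Lemma 6(a). On the half-line we count the first $d$ sites separately; they contain at most $\delta$ particles on average. By reversibility, appearances are as likely as disappearances. Summing over sites and using (6),
$$\limsup_{p\to0}\mathbb P(\Xi_t^p\cap I\ne\Xi_0^p\cap I)\le2\delta+2|I|(\delta+KC_{\delta/2}t).\tag{7}$$
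The right side tends to $0$ when $t\to0$ and then $\delta\to0$. The estimate also holds on $\mathbb Z$.

### 6.2. Continuity in space

Fix $t>0$ and $g\in\mathcal G$, with $\psi$ supported in $(0,A)$. Put $u_s=P_sg_p$. We write configurations as concatenated words, and $\beta$ denotes an infinite Bernoulli($p$) word.

**Lemma 8.** *Let $1\le j<d\le1/p$. For every finite word $\alpha$ and every $s\le t\tau$,*
$$\mathbb E\big|u_s(\alpha\beta)-u_s(\alpha0^j\beta)\big|\le(1+A)\varepsilon,$$
*where*
$$\varepsilon=2pd+pj\Big(1+(1+A)\operatorname{Lip}(\psi)+\frac{Kt\tau}{T(d)}\Big).$$

*Proof.* Let $\Delta(a)$ be the supremum of the left side over words $\alpha$ of length $a$ and over $s\le t\tau$. By orientation, $\Delta(a)=0$ for $a\ge A/p$. We construct a coupling that pushes the inserted zeros to the right.

Take three independent objects:

- a geometric variable $Y\ge1$ with parameter $p$;
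- a half-line process $\zeta$ started from $\alpha000\cdots$;
- a stationary half-line process $\xi$.

Set $\beta=0^{Y-1}1\,\xi(0)$ and $z=a+Y$. In this proof $\rho_y$ refers to $\zeta$. For $y>a$ it increases with $y$, and $\zeta$ is empty to the right of $y$ up to and including time $\rho_y$.

Start $\eta'$ from $\alpha0^j\beta$. Its sites $\le z+j$ use the clocks and coins of $\zeta$, and its site $z+j+i$ uses those of site $i$ of $\xi$.

Start $\eta$ from $\alpha\beta$. Up to and including time $\rho_z$, its sites $\le z$ use the clocks and coins of $\zeta$, and its site $z+i$ uses those of site $i$ of $\xi$. After $\rho_z$, the sites in $(z,z+d]$ switch to the clocks and coins of $\zeta$.

The switch occurs at a stopping time. So, given $\beta$, both $\eta$ and $\eta'$ are East processes in the joint filtration. Put $r=\rho_{z+j}$ and apply the strong Markov property at $r\wedge s$. There are three cases.

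*Case 1: $s<\rho_z$.* Then
$$\eta(s)=\zeta_{[1,z-1]}(s)\,1\,\xi(s),\qquad\eta'(s)=\zeta_{[1,z-1]}(s)\,0^j1\,\xi(s).$$
The expected number of shifted particles that can affect $g_p$ is at most $1+A$. This case contributes at most $(1+A)\operatorname{Lip}(\psi)\,pj$.

*Case 2: $\rho_z\le s<r$.* Given $\zeta$ and its clocks, at most $j$ values of $z$ have this property. Each has probability at most $p$. This case contributes at most $pj$.

*Case 3: $r\le s$.* Call the coupling *bad* if $\xi$ is nonempty on $[1,d]$ at time $\rho_z$ or at time $r$, or has a legal ring at $d$ between these times. By telescoping,
$$\mathbb E[r\wedge s-\rho_z\wedge s]\le p\,\mathbb E\sum_{y>a}(\rho_{y+j}\wedge s-\rho_y\wedge s)\le pjs.$$
Both times are independent of $\xi$. By Lemma 6(a), the probability of being in Case 3 with a bad coupling is at most $2pd+Kpjs/T(d)$.

Suppose the coupling is not bad. At time $\rho_z$, the processes $\eta$ and $\zeta$ agree on $[1,z+d]$, and they continue to agree there. During $[\rho_z,r]$, site $z+d$ of $\eta$ and site $d$ of $\xi$ are both empty. Hence $\eta_{z+i}=\xi_i$ for all $i>d$ throughout this interval. Put
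$$\alpha'=\zeta_{[1,z+j]}(r),\qquad\beta'=(\xi_{j+i}(r))_{i\ge1}.$$
Since $\xi(r)$ is empty on $[1,d]$, we obtain
$$\eta(r)=\alpha'\beta',\qquad\eta'(r)=\alpha'0^j\beta'.$$
Given $Y$ and the clocks and coins of $\zeta$, the word $\beta'$ is Bernoulli($p$). Dropping the indicator that the coupling is not bad, we see that the remaining contribution is at most $\mathbb E\Delta(z+j)$.

Altogether,
$$\Delta(a)\le\varepsilon+\mathbb E\Delta(a+Y+j).$$
Iterating with independent copies $Y_i$ of $Y$ gives
$$\Delta(a)\le\varepsilon\sum_{n\ge0}\mathbb P(Y_1+\dots+Y_n<A/p)\le(1+A)\varepsilon.\qquad∎$$

### 6.3. The limit on the half-line

Represent $\Pi$ by its independent exponential gaps $e_1,e_2,\dots$, and let $h=-\log(1-p)$. The lattice configuration with gaps $\lceil e_i/h\rceil$ has law $\pi$. Composition with this map defines a multiplicative isometry $J_p:L^2(\pi)\to L^2(\Pi)$. As $p\to0$, we have $J_pJ_p^*\to\mathrm{Id}$ strongly, and $J_pg_p\to g$ for $g\in\mathcal G$. The operators
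$$Q_t^p=J_pP_{t\tau}J_p^*$$
are self-adjoint Markov contractions with $Q^p_sQ^p_t=Q^p_{s+t}$.

Fix $g$, $t$ and a sequence $p\to0$. We claim that the functions $U_p=J_pP_{t\tau}g_p$ are relatively compact in $L^2(\Pi)$.

They take values in $[0,1]$. On the event $e_1+\dots+e_n>2A$ they depend only on $e_1,\dots,e_n$. So, for large $n$, they are uniformly close to their conditional expectations given these $n$ gaps.

Increasing $e_i$ by $v$ inserts $\lfloor v/h\rfloor$ or $\lfloor v/h\rfloor+1$ zeros after the $(i-1)$-th particle. Apply Lemma 8 with $d=\lfloor\delta/p\rfloor$, use (6), and finally let $\delta\to0$. This gives, for each $i$,
$$\lim_{v_0\to0}\ \limsup_{p\to0}\ \sup_{0\le v\le v_0}\ \Pi\big|U_p(\dots,e_i+v,\dots)-U_p(\dots,e_i,\dots)\big|=0.$$
The Kolmogorov–Riesz theorem now applies to the conditional expectations on compact boxes of $(0,\infty)^n$. Since the functions are bounded, the claim follows.

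We have $\|Q^p_tg-U_p\|_2\to0$. A diagonal argument gives a subsequence along which $Q_t^p$ converges strongly for all rational $t\ge0$. Moreover,
$$\|Q^p_{s+t}g-Q^p_sg\|_2\le\|Q^p_tg-g\|_2,$$
and (7) makes the right side small, uniformly as $p\to0$, when $t$ is small. Hence $Q^p_t\to Q_t$ strongly for all $t\ge0$.

Strong convergence preserves products. So $(Q_t)$ is a strongly continuous self-adjoint Markov semigroup, and
$$\|Q_tf-\Pi f\|_2\le e^{-t}\|f-\Pi f\|_2.$$
Multiplication by $J_pg_p$ also converges strongly to multiplication by $g$. Thus, for $t_1<\dots<t_n$ and $g_i\in\mathcal G$,
$$\mathbb E\prod_{i=1}^ng_i(\Xi^p_{t_i})\longrightarrow\Pi\big(g_1Q_{t_2-t_1}(g_2\cdots Q_{t_n-t_{n-1}}g_n)\big).$$
This is convergence to the stationary Markov process with semigroup $(Q_t)$.

The event in (2) is closed, so (2) follows from (7). Property (1) was proved in Section 4 for bounded $\theta/\tau$.

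### 6.4. The limit on the line

We localize as in [2]. Let $\eta$ be stationary on $\mathbb Z$. For $A\ge1$, let $\eta^A$ have a permanent particle at $-\lceil A/p\rceil$, and the same initial state, clocks and coins as $\eta$ to its right. Fix a rescaled time horizon $t_*$.

Choose $\lfloor A\rfloor$ disjoint blocks of length $\lfloor1/(32p)\rfloor$ in $(-A/p,-A/(2p))$. Call a block a *barrier* if it is initially empty and its last site has no legal ring by time $t_*\tau$ in either process. Condition on everything to the left of a block. By Corollary 7(b) and (6), it is a barrier with probability at least some $q=q(t_*)>0$, independent of $p$.

The two processes agree to the right of any barrier. So they agree to the right of $-A/(2p)$ during $[0,t_*\tau]$, except with probability at most
$$\varepsilon_A=(1-q)^{\lfloor A\rfloor}.$$

Along the subsequence of Section 6.3, the rescaled $\eta^A$ converges to a translate $\Xi^A$ of the half-line limit. Call its semigroup $Q^A$. Since $\varepsilon_A\to0$, the finite-dimensional distributions of $\Xi^p$ also converge, to those of a process $\Xi$. On $(-A/2,\infty)$ and at times up to $t_*$, the finite-dimensional laws of $\Xi$ and $\Xi^A$ are within $\varepsilon_A$ in total variation.

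Define $\mathcal G$ and $\Pi$ on $\mathbb R$ as before, and set $Q_tg=\mathbb E[g(\Xi_t)\mid\Xi_0=\cdot\,]$. Let $g\in\mathcal G$, let $A$ be large, and let $f$ be in the span of $\mathcal G$. Apply Cauchy–Schwarz to the coupling and pass to the limit, noting that $\eta^A$ is independent of the initial state to the left of its boundary. We get
$$|\Pi(f\,(Q_tg-Q^A_tg))|\le\|f\|_2\sqrt{\varepsilon_A}.$$
Therefore $\|Q_tg-Q_t^Ag\|_2\le\sqrt{\varepsilon_A}$.

Let $s+t\le t_*$, and let $\Phi$ be a finite product of functions in $\mathcal G$ of the states at times $\le s$. Then
$$\mathbb E[\Phi(\Xi^A)\,g(\Xi^A_{s+t})]=\mathbb E[\Phi(\Xi^A)\,Q^A_tg(\Xi^A_s)].$$
For large $B<A/2$, replace $Q^A_tg$ by $Q^B_tg$, at a cost of at most $\sqrt{\varepsilon_A}+\sqrt{\varepsilon_B}$. The function $Q^B_tg$ depends only on the points in $(-B,\infty)$. Letting $A\to\infty$ and then $B\to\infty$ gives
$$\mathbb E[\Phi(\Xi)\,g(\Xi_{s+t})]=\mathbb E[\Phi(\Xi)\,Q_tg(\Xi_s)].$$
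So $\Xi$ is Markov. Stationarity, reversibility and the correlation bound $e^{-t}$ pass to the limit from the lattice. Properties (1) and (2) follow as on the half-line, and (2) implies strong continuity. ∎
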